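\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\PP}{\mathbb{P}} \newcommand{\Z}{\mathbb{Z}} \newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}} \newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}} \newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}} \newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}} \newcommand{\cW}{\mathcal{W}}
\newcommand{\sZ}{\mathsf{Z}} \newcommand{\sM}{\mathsf{M}}
\newcommand{\pd}{\partial} \newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Hom}{Hom} \DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title[GV Invariants, del Pezzo Surfaces and Vafa--Witten Series]
{Gopakumar--Vafa BPS Invariants, del Pezzo Surfaces and Vafa--Witten Series: The Compact Case}
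\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guo and Zhou expressed the leading Gopakumar--Vafa invariants of local $\PP^2$ through Hilbert schemes and a quasimodular form. We extend their theorem to every projective Calabi--Yau 3-fold containing a contractible del Pezzo surface $S$, which may be singular. For each curve class $\beta$ with $S\cdot\beta<0$, whether or not it comes from $S$, we prove an exact formula valid in all genera. Its ingredients are the Vafa--Witten series of $S$ and the invariants of finitely many classes with $S\cdot\beta'\geq0$. For smooth $S$ the leading terms are again quasimodular and quadratic.
\end{abstract}

\maketitle

\section{Introduction}

The Gopakumar--Vafa (GV) invariants $n^g_\beta$ of a Calabi--Yau 3-fold \cite{GV} are integers which encode its Gromov--Witten theory in all genera. They are seldom known in closed form. For local $\PP^2$, Katz, Klemm and Vafa \cite{KKV} predicted their values when the genus is close to its maximum $g(d)=\binom{d-1}{2}$. Guo and Zhou \cite{GZ} proved and extended this prediction by means of the topological vertex. Put
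\[
[k]=1-q^k,\qquad [\infty]!=\prod_{k\geq1}[k],\qquad G_2=\sum_{k\geq1}\frac{kq^k}{1-q^k}.
\]
In terms of the transformed invariants $N^g_d$ of \S\ref{sec:Transformed}, their main theorem says that, modulo $q^{2d-4}$,
\begin{multline}\label{eqn:GZ}
(-1)^{d-1}\sum_{\delta\geq0}N_d^{g(d)-\delta}q^\delta
\equiv\frac{[1]^2[2]}{[\infty]!^3}\biggl(\binom{d+2}{2}-3G_2\biggr)\\
-\frac{3q^{d-1}[2][3]}{[\infty]!^3}\biggl(\binom{d+1}{2}-3G_2-\frac{3q^3}{[3]}\biggr).
\end{multline}
One sees here the Euler numbers of Hilbert schemes, a quasimodular form, and polynomials of degree two in $d$. Wang and Yang \cite{WY} recently carried the vertex computation up to $\delta=3d-1$.

Guo and Zhou expressed the hope that their formula has an analogue for compact Calabi--Yau 3-folds, where the vertex is not available. We give such an analogue, with no restriction on the genus.

Let $Y$ be a smooth complex projective 3-fold with $K_Y\cong\cO_Y$ and $H^1(\cO_Y)=0$. We call a prime divisor $S\subset Y$ a \emph{contractible del Pezzo surface} if there is an ample $\Q$-divisor $\omega$ such that
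\[
A=\omega+S
\]
is numerically trivial on $S$. We fix such an $\omega$. The surface need not be smooth, or even normal. Every exceptional divisor of a primitive contraction of a divisor to a point is an example. So is the zero section of a smooth Weierstrass model $\pi:Y\to S$ over any smooth del Pezzo surface, with $\omega=S-2\pi^*K_S$.

Let $N_1(Y)$ be the group of 1-cycles modulo numerical equivalence. Put
\[
\kappa=S^3>0,\qquad H=-S^2\in N_1(Y),\qquad \deg c=-S\cdot c\quad (c\in N_1(Y)).
\]
We record the stable pair invariants $P_{n,\beta}$ of $Y$, which are equivalent to its GV invariants, in the series
\[
Z_\beta(q)=\sum_n(-1)^{n+S\cdot\beta}P_{n,\beta}\,q^n,\qquad Z_0=1.
\]
For $r\geq1$ let $h_{r,c}(q)$ be the Vafa--Witten series counting semistable sheaves of rank $r$ and first Chern class $c$ on $S$; see \S\ref{sec:VW}. For smooth $S$ and $r=1$ it counts points of Hilbert schemes.

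We consider arrays $\varphi=(\varphi_{r,c})$ of Laurent series indexed by $\Z\times N_1(Y)$. The curve counts form the array $\sZ$ given by
\begin{equation}\label{eqn:Array}
\sZ_{r,\,\beta+\binom r2H}=q^{\,r\deg\beta+\kappa\binom{r+1}{3}}Z_\beta\qquad(r\in\Z).
\end{equation}
With $D=q\frac{d}{dq}$, define operators on arrays by
\begin{align}
(\pd_{\rho,\gamma}\varphi)_{r,c}&=\bigl((\rho+\rho\deg c-r\deg\gamma-D)h_{\rho,\gamma}\bigr)\cdot\varphi_{r+\rho,\,c+\gamma},\label{eqn:Partial}\\
(T\varphi)_{r,c}&=q^{\deg c}\varphi_{r-1,\,c-(r-1)H}.\label{eqn:T}
\end{align}
For an interval $I\subset(-\infty,0)$ put
\begin{equation}\label{eqn:W}
W_I=\prod_{\mu\in I}\exp\Bigl(\sum_{\rho\geq1,\ \deg\gamma=\mu\rho\kappa}\pd_{\rho,\gamma}\Bigr),
\end{equation}
with $\mu$ increasing from left to right. We abbreviate $W=W_{(-\infty,0)}$ and $W_1=W_{[-1,0)}$. Finally, $\Pi_+$ keeps the entries with $\deg c>0$, and $\Pi_-$ those with $\deg c\leq0$.

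\begin{thm}\label{thm:Main}
For every contractible del Pezzo surface $S\subset Y$,
\begin{equation}\label{eqn:Main}
\sZ=W\sum_{k\geq0}(\Pi_+TW_1)^k\,\Pi_-W^{-1}\sZ,
\end{equation}
and each coefficient on the right is a finite sum. The right-hand side involves $Z_{\beta'}$ only for $S\cdot\beta'\geq0$. Thus
\begin{equation}\label{eqn:Linear}
Z_\beta=\sum_{S\cdot\beta'\geq0,\ A\cdot\beta'=A\cdot\beta}\Psi_{\beta-\beta',\,S\cdot\beta'}(q)\,Z_{\beta'},
\end{equation}
a finite sum whose coefficients are given in terms of the $h_{r,c}$ by \eqref{eqn:Psi}. In particular the GV invariants with $S\cdot\beta<0$ are determined, in every genus, by the $h_{r,c}$ and the GV invariants with $S\cdot\beta\geq0$.

If $S$ is smooth, the $\Psi_{\gamma,s}$ depend only on $S$ and on the map $\Pic S\to N_1(Y)$. They are then rational functions invariant under $q\mapsto q^{-1}$.
\end{thm}

The classes with $A\cdot\beta=0$ are those of the local surface. For them the only input in \eqref{eqn:Linear} is $Z_0=1$. Our main concern is with the other classes, whose curves leave $S$. The three features of \eqref{eqn:GZ} survive for these too. Put $Z=\sum_\beta Z_\beta t^\beta$, and define rational functions $u_\beta(q)$, $u'_\beta(q)$ by
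\[
\sum_\beta u_\beta t^\beta=\frac1Z\sum_\beta q^{\deg\beta}Z_\beta t^\beta,\qquad
\sum_\beta u'_\beta t^\beta=\frac1Z\sum_\beta(\deg\beta)\,q^{\deg\beta}Z_\beta t^\beta.
\]
For smooth $S$ and $\gamma\in\Pic S$, let $g(\gamma)$ be the arithmetic genus and $\chi(\gamma)=\chi(\cO_S(\gamma))$. We write $\gamma$ also for its image in $N_1(Y)$.

\begin{thm}\label{thm:Leading}
Let $S$ be smooth. For every $\alpha$ there is a constant $C$ with the following property. Suppose that $A\cdot\beta\leq\alpha$, that $b=\omega\cdot\beta>0$, and that $g>1+b^2/(4\kappa)+Cb$. Then $(-1)^{S\cdot\beta-1}N^g_\beta$ is the coefficient of $q^{1-g}$ in
\begin{equation}\label{eqn:Leading}
\frac{[1]^2[2]}{[\infty]!^{e(S)}}\sum_{\substack{\gamma\in\Pic S\\ \deg\gamma>b/2}}q^{1-g(\gamma)}
\Bigl(u_{\beta-\gamma}\bigl(\chi(\gamma)-e(S)G_2\bigr)+u'_{\beta-\gamma}\Bigr).
\end{equation}
\end{thm}

As a sample, take the Weierstrass model over $\PP^2$, with fibre $f$ and a line $\ell\subset S$. For fixed $\delta$ and large $d$, the number $(-1)^{d-1}N_{f+d\ell}^{g(d)+1-\delta}$ is the coefficient of $q^\delta$ in
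\begin{equation}\label{eqn:Sample}
\frac{[2]\,(3[1]^2-540q)}{[\infty]!^3}\biggl([1]\Bigl(\binom{d+2}{2}-3G_2\Bigr)-1\biggr).
\end{equation}

The closest earlier work is Toda's \cite{To3}. He treated $S=\PP^2$ in a compact $Y$ to which $\cO(1)$ extends. Using the McKay correspondence and a spherical twist, he showed that the stable pair invariants with $S\cdot\beta<0$ can be expressed through those of smaller classes and counts of sheaves on $S$. His theorem is stated under a conjecture on moduli of complexes. Its formulas involve the general wall-crossing coefficients, and he remarks that they seem hard to express by generating series. Theorem \ref{thm:Main} is an identity of generating series, and it covers every contractible del Pezzo surface.

The idea of counting all twists by $\cO_Y(rS)$ together is taken from \cite{To3}. Conjugation by a torsion-free class in the Hall algebra comes from the proofs of the DT/PT correspondence \cite{Br1,ST}. Walls at which a curve is destabilized by a sheaf on an ample divisor are used in \cite{FT,AFKPS}. Our proof combines these ideas with a cohomological lower bound (Proposition \ref{prop:Bound}), which turns the invariance under twisting into a $q$-adic contraction.

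Sections \ref{sec:Curves} and \ref{sec:Sheaves} contain the background on curves and on sheaves. In Section \ref{sec:Closed} we prove Theorem \ref{thm:Main} and compare it with mirror symmetry. In Section \ref{sec:LeadingGV} we prove Theorem \ref{thm:Leading} and compare it with \eqref{eqn:GZ}.

\section{Counting Curves in Calabi--Yau 3-folds}\label{sec:Curves}

Throughout, rational functions are expanded at $q=0$, and $O(q^m)$ denotes a Laurent series with no exponent smaller than $m$.

\subsection{Stable pairs and Gopakumar--Vafa invariants}
Let $I_{n,\beta}$ be the Behrend-weighted Euler characteristic of the Hilbert scheme of subschemes $V\subset Y$ with $\dim V\leq1$, $[V]=\beta$ and $\chi(\cO_V)=n$. Only finitely many effective classes have bounded $\omega$-degree, and for each of them $\chi(\cO_V)$ is bounded below. The invariants $P_{n,\beta}$ are defined in \cite{PT}. By \cite[Theorem 1.1]{Br1},
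\begin{equation}\label{eqn:DTPT}
\sum_n(-1)^{n+S\cdot\beta}I_{n,\beta}q^n=\Theta\cdot Z_\beta,\qquad
\Theta=\sum_nI_{n,0}(-q)^n\in1+q\Z[[q]],
\end{equation}
and $Z_\beta$ is a rational function invariant under $q\mapsto q^{-1}$.

Put $\log Z=\sum_\beta F_\beta t^\beta$ and
\[
B_\beta(q)=\sum_{g\geq0}(-1)^{g-1}n^g_\beta\,(q^{1/2}-q^{-1/2})^{2g-2}.
\]
The $n^g_\beta$ are integers \cite{IP} and vanish for $g\gg0$ \cite{DIW}. The correspondence between Gromov--Witten and stable pair invariants \cite{Par} reads
\begin{equation}\label{eqn:GV}
(-1)^{S\cdot\beta}F_\beta(q)=\sum_{k|\beta}\frac1kB_{\beta/k}(q^k).
\end{equation}
The genus $g$ term of $B_\beta$ begins at $q^{1-g}$, so $B_\beta$ modulo $q^2$ determines all the $n^g_\beta$.

\subsection{Transformed Gopakumar--Vafa invariants}\label{sec:Transformed}
As in \cite{GZ}, define $N^g_\beta$ by
\[
\sum_gN^g_\beta\,(q^g+q^{g-2}+\dots+q^{-g})=\sum_g(-1)^gn^g_\beta\,(q^{1/2}-q^{-1/2})^{2g}.
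\]
Multiplication by $[2]$ turns the left-hand side into $\sum_gN^g_\beta(q^{-g}-q^{g+2})$. Hence
\begin{equation}\label{eqn:N}
-N^g_\beta\ \text{ is the coefficient of $q^{1-g}$ in }\ [1]^2[2]B_\beta.
\end{equation}

\section{Counting Sheaves on a del Pezzo Surface}\label{sec:Sheaves}

In this section we define the series $h_{r,c}$ and specify the arrays on which the operators \eqref{eqn:W} act.

\subsection{Numerical classes}
The surface $S$ is integral and Gorenstein, and $K_S=\cO_S(S)$ is anti-ample. The divisor $A$ is nef and big. By the base point free theorem, a large multiple $L$ of $A$ is a line bundle trivial on $S$, and $L(-S)$ is ample. The Kawamata--Viehweg vanishing theorem for $L$ and $L(-S)$ gives $H^{>0}(\cO_S)=0$. Thus $\chi(\cO_S)=\chi(K_S)=1$.

Let $\Gamma=\Z\times N_1(Y)\times\Z$. We identify $z=(r,c,n)\in\Gamma$ with the numerical K-theory class which is the sum of $r[\cO_S]$ and the class with Chern character $(0,0,c,n)$. Any sheaf supported on the union of $S$ and a curve has its class in $\Gamma$. We put $\deg z=\deg c$ and call $A\cdot c$ the \emph{level} of $z$. Note that $\omega\cdot c=A\cdot c+\deg c$, and that sheaves supported on $S$ have level $0$.

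For $v=(\rho,\gamma,m)$, the Riemann--Roch theorem gives
\begin{gather}
\chi(z)=r+n,\qquad \chi(v,z)=\rho\deg c-r\deg\gamma,\notag\\
z(S):=z\otimes\cO_Y(S)=(r,\,c-rH,\,n-\deg c).\label{eqn:Twist}
\end{gather}
A sheaf $E$ has \emph{type} $z$ if $[E]=[\cO_Y]-z$. Then $E(S)$ has type
\[
\tau z=(z-[\cO_S])(S)=(r-1,\,c-(r-1)H,\,n-\deg c).
\]
We also set
\[
w(v,z)=\chi([\cO_Y]-z,\,v)=\rho+m+\rho\deg c-r\deg\gamma.
\]
Twisting preserves the Euler form, so
\begin{equation}\label{eqn:Equivariance}
\tau(z+v)=\tau z+v(S),\qquad w(v(S),\tau z)=w(v,z).
\end{equation}

\subsection{Estimates for semistable sheaves}
Semistable means Gieseker semistable on $Y$ with respect to $\omega$. A pure sheaf of class $(r,c,n)$ with $r>0$ is supported on $S$. Indeed $A\cdot\omega\cdot S=0$, while $A\cdot\omega\cdot S'>0$ for every other prime divisor $S'$. The \emph{slope} of such a sheaf is
\[
\mu=\frac{\deg c}{r\kappa}.
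\]
Reduced Hilbert polynomials of these sheaves are ordered lexicographically by $(\mu,n/r)$. Twisting by $\cO_Y(S)$ preserves their semistability and lowers $\mu$ by $1$.

\begin{lem}\label{lm:Semistable}
Let $F$ be semistable of class $(r,c,n)$, $r>0$, and of slope $\mu$.

(a) $F$ is an $\cO_S$-module. We have $H^0(F)=0$ if $\mu<0$, and $H^2(F)=0$ if $\mu>-1$.

(b) If $-1<\mu<0$, then $n\leq-r$.

(c) If $-k\leq\mu<0$ for an integer $k$, then $n\leq\frac{k-1}{2}|\deg c|$.
\end{lem}

\begin{proof}
The map $F(-S)\to F$ goes from slope $\mu+1$ to slope $\mu$, so it is zero. The sheaves $\cO_S$ and $K_S$ are stable of slopes $0$ and $-1$. Since $H^0(F)=\Hom(\cO_S,F)$ and $H^2(F)^*=\Hom(F,K_S)$, we get (a). For $-1<\mu<0$ it follows that $r+n=\chi(F)\leq0$, which is (b).

We next show that $h^0(F)\leq r$ for a slope semistable $\cO_S$-module of slope $0$. A nonzero section embeds $\cO_S$ in $F$. By semistability, $\cO_S$ has finite colength in its saturation. As $S$ is Cohen--Macaulay, it equals its saturation. So $F/\cO_S$ is zero or slope semistable of slope $0$, and the claim follows by induction on $r$.

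Hence $n\leq0$ for $\mu=0$. By (b) and \eqref{eqn:Twist}, $n\leq0$ whenever $-1\leq\mu\leq0$. Applying \eqref{eqn:Twist} repeatedly, we find for all $\mu\leq0$ that
\[
n\leq r\kappa\sum_{i\geq1}\max(0,-\mu-i).
\]
The sum is a convex function of $\mu$, equal to $0$ at $0$ and to $\binom k2$ at $-k$. On $[-k,0]$ it is therefore at most $\frac{k-1}{2}|\mu|$.
\end{proof}

Call $v\in\Gamma$ \emph{negative} if it is the class of a semistable sheaf with $r>0$ and $\mu<0$. Call a subset $\Sigma\subset\Gamma$ \emph{tame} if, on each level of $\Sigma$, the degree is bounded below, and $n$ is bounded below on every subset of bounded degree.

\begin{lem}\label{lm:Finite}
Let $\Sigma$ be tame. For each $z\in\Gamma$ there are only finitely many sequences $v_1,\dots,v_l$ of negative classes, $l\geq0$, with $z+\sum v_i\in\Sigma$. The set of $z$ admitting such a sequence is tame.
\end{lem}

\begin{proof}
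Fix the level of $z$ and an upper bound for $\deg z$. Each $\deg v_i$ is a negative integer, and their sum is bounded below. This bounds $l$, the degrees and the slopes. By Lemma \ref{lm:Semistable}(c), the last coordinates $n_i$ of the $v_i$ are bounded above. Since $n(z)+\sum n_i$ is bounded below, so is $n(z)$. Together with $\deg z\geq\deg(z+\sum v_i)$, this proves the second assertion.

For fixed $z$ the $n_i$ are also bounded below. The rank of $v_i$ is at most $|\deg v_i|/\kappa$ if its slope is at most $-1$. Otherwise it is at most $-n_i$, by Lemma \ref{lm:Semistable}(b). So finitely many Hilbert polynomials occur, and semistable sheaves with a given Hilbert polynomial form a bounded family \cite[Theorem 3.3.7]{HL}.
\end{proof}

\subsection{Vafa--Witten series}\label{sec:VW}
We use Joyce's Hall algebra of stack functions on the stack of coherent sheaves on $Y$, with the subsheaf as the left factor of the product $*$. A constructible set $\mathcal C$ of sheaves has a characteristic element $\delta_{\mathcal C}$. For each reduced Hilbert polynomial, write
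\[
\log\Bigl(1+\sum_v\delta^v_{ss}\Bigr)=\sum_v\epsilon^v,
\]
where $v$ runs over the classes with that polynomial and $\delta^v_{ss}$ belongs to the semistable sheaves of class $v$. We need the following result of Joyce and Song \cite[Theorems 3.11 and 5.14, \S5.4]{JS}.

\begin{thm}\label{thm:JS}
There is a Lie subalgebra of the Hall algebra which contains every $\epsilon^v$. It has a graded homomorphism $\Phi$ to the Lie algebra with basis $\lambda^u$, indexed by numerical classes, and bracket
\[
[\lambda^u,\lambda^{u'}]=(-1)^{\chi(u,u')}\chi(u,u')\,\lambda^{u+u'}.
\]
Let $\mathcal C$ be an open substack of sheaves of class $u$ which is a $\C^*$-gerbe over a scheme of finite type. Then $\delta_{\mathcal C}$ lies in the subalgebra, and $\Phi(\delta_{\mathcal C})$ is $-\lambda^u$ times the Behrend-weighted Euler characteristic of that scheme.
\end{thm}

The generalized Donaldson--Thomas invariants are defined by $\Phi(\epsilon^v)=-\overline{DT}(v)\lambda^v$. We put
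\begin{gather*}
\sigma(r,c,n)=(-1)^{r+(r+1)\deg c},\qquad J(v)=-\sigma(v)\overline{DT}(v),\\
h_{r,c}(q)=\sum_nJ(r,c,n)\,q^{-n}.
\end{gather*}
Both $\sigma$ and $\overline{DT}$ are unchanged by twisting, so $J(v(S))=J(v)$.

Suppose $S$ is smooth. A semistable $F$ has $\Hom(F,F\otimes K_S)=0$. Hence $\Ext^2_S(F,F)=0$ and $\Ext^1_Y(F,F)=\Ext^1_S(F,F)$. The semistable stack on $Y$ is therefore the smooth stack of $(-K_S)$-semistable sheaves on $S$. So $J(r,c,n)$ is a sum of invariants of $S$ alone, taken over the first Chern classes in $\Pic S$ with image $c$ (compare \cite[\S2]{To2}). In the absence of strictly semistable sheaves these are the Euler numbers of moduli spaces considered in \cite{VW}. By G\"ottsche's formula \cite{Got}, the contribution of $-\gamma\in\Pic S$ in rank one is
\begin{equation}\label{eqn:RankOne}
q^{1-g(\gamma)}\sum_{m\geq0}e(S^{[m]})q^m=\frac{q^{1-g(\gamma)}}{[\infty]!^{e(S)}}.
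\end{equation}

\subsection{The operators}
We view an array as a function on $\Gamma$, by $\varphi_{r,c}=\sum_n\varphi(r,c,n)q^n$. Then $(T\varphi)(z)=\varphi(\tau z)$, and $\pd_{\rho,\gamma}$ is the sum over $v=(\rho,\gamma,m)$, $m\in\Z$, of the operators
\[
(\pd_v\varphi)(z)=J(v)\,w(v,z)\,\varphi(z+v).
\]
If $v$ and $v'$ have the same slope, then $\chi(v,v')=0$, and so $\pd_v$ and $\pd_{v'}$ commute.

Let $\cW$ be the space of arrays with tame support. By Lemma \ref{lm:Finite}, each $W_I$ is a well-defined automorphism of $\cW$. All our operators preserve the level and are linear over $\Q((q))$. The value of $W_I^{\pm1}\varphi-\varphi$ at $z$ involves only values of $\varphi$ in degree less than $\deg z$.

The array \eqref{eqn:Array} is the unique one with $T\sZ=\sZ$ and $\sZ_{0,\beta}=Z_\beta$. On a given level and below a given degree, only finitely many pairs $(r,\beta+\binom r2H)$ have $\beta$ effective or zero. Hence $\sZ\in\cW$.

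\section{Closed Formula for Gopakumar--Vafa Invariants}\label{sec:Closed}

In this section we study the array
\[
\sM=W^{-1}\sZ\in\cW.
\]
The exponents of $q$ in $\sZ$ can tend to $-\infty$ quadratically with the degree. We will see that in $\sM$ they are bounded below on each level.

\subsection{An identity in the Hall algebra}
Consider four classes of sheaves on $Y$.
\begin{itemize}
\item $\cF$ consists of $0$ and the pure two-dimensional sheaves with set-theoretic support $S$ whose Harder--Narasimhan factors have negative slope.
\item $\cI$ consists of the sheaves $I_X(-jS)$, where $j\in\Z$ and $X\subset Y$ is a subscheme of dimension at most one.
\item $\cN$ consists of the sheaves $E$ with $E_\tors\in\cF$ and $E/E_\tors\in\cI$.
\item $\cM$ consists of the $E\in\cN$ with $\Hom(E,F)=0$ for all $F\in\cF$.
\end{itemize}
The class $\cF$ is closed under subsheaves and extensions. The types of the members of $\cI$ form a tame set, for the same reason that $\sZ\in\cW$. By Lemma \ref{lm:Finite}, all products below are thus finite sums in each type.

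\begin{lem}\label{lm:Hall}
We have $\delta_\cF*\delta_\cI=\delta_\cN=\delta_\cM*\delta_\cF$.
\end{lem}

\begin{proof}
Let $0\to E'\to E\to F\to0$ be exact with $F\in\cF$. Then $E_\tors/E'_\tors$ embeds in $F$, and $E'=E$ away from $S$. A line bundle trivial away from $S$ has the form $\cO_Y(-jS)$. Hence $E\in\cN$ if and only if $E'\in\cN$.

Now fix $E\in\cN$. For any such sequence,
\[
[E]=[E'/E'_\tors]+[E'_\tors]+[F],
\]
so by Lemma \ref{lm:Finite} there are finitely many possibilities for $[F]$. Choose the sequence so that $F$ has the largest rank. Then $E'\in\cM$, for the kernel of a nonzero map from $E'$ to a member of $\cF$ would give a quotient of larger rank. If $E''\subset E$ also lies in $\cM$ and has quotient in $\cF$, then the maps $E'\to E/E''$ and $E''\to E/E'$ vanish. So $E''=E'$.

Thus each $E\in\cN$ has a unique subsheaf in $\cM$ with quotient in $\cF$. It also has a unique subsheaf in $\cF$ with quotient in $\cI$, namely $E_\tors$.

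In a fixed type, $\cN$ is the image of finitely many stacks of extensions of finite type, so it is constructible. So is $\cM$, which is obtained by removing the images of the stacks of sequences as above with $F\neq0$. The two uniqueness statements say that the stacks defining the two products map to $\cN$ by equivalences on groupoids of $\C$-points. This gives the equalities, by \cite[Lemma 3.2]{Br2}.
\end{proof}

\begin{prop}\label{prop:Support}
If $(\Theta\cdot\sM)(z)\neq0$, then $\cM$ contains a sheaf of type $z$.
\end{prop}

\begin{proof}
By the Harder--Narasimhan filtration \cite[Theorem 5.11]{Joy}, $\delta_\cF$ is a product of factors $\exp(\sum\epsilon^v)$ with $v$ negative. There is one factor for each reduced Hilbert polynomial, in decreasing order. Lemma \ref{lm:Hall} gives
\begin{equation}\label{eqn:Conjugate}
\delta_\cM=\delta_\cF*\delta_\cI*\delta_\cF^{-1}
=\prod\exp\Bigl(\sum\operatorname{ad}\epsilon^v\Bigr)\,\delta_\cI.
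\end{equation}
We apply $\Phi$, using the bases
\[
y_v=\sigma(v)\lambda^v,\qquad x_z=-(-1)^{\chi(z)}\sigma(z)\,\lambda^{[\cO_Y]-z}.
\]
Since $\sigma(z-v)=(-1)^{\chi(v,z)}\sigma(z)\sigma(v)$, we have
\[
\Phi(\epsilon^v)=J(v)y_v,\qquad [y_v,x_z]=-w(v,z)\,x_{z-v}.
\]
Identify an array $\varphi$ with $\sum_z\varphi(z)x_z$. As $w(v,z+v)=w(v,z)$, the operator $\operatorname{ad}\Phi(\epsilon^v)$ becomes $-\pd_v$. Operators of equal slope commute, so the product in \eqref{eqn:Conjugate} becomes $W^{-1}$.

The members of $\cI$ of type $(0,\beta,n)$ form an open substack which is a $\C^*$-gerbe over the Hilbert scheme. They contribute $(-1)^{n+\deg\beta}I_{n,\beta}\,x_{(0,\beta,n)}$ to $\Phi(\delta_\cI)$. The other types are obtained by twisting, and the sign $(-1)^{\chi(z)}\sigma(z)=(-1)^{n+(r+1)\deg c}$ is invariant under $\tau$. So $\Phi(\delta_\cI)=\Theta\cdot\sZ$ by \eqref{eqn:DTPT}. We conclude that $\Phi(\delta_\cM)=\Theta\cdot\sM$.
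\end{proof}

\subsection{A lower bound}

\begin{prop}\label{prop:Bound}
For every $\alpha$ there is a constant $C_0$ such that $\sM(r,c,n)=0$ whenever $A\cdot c\leq\alpha$ and $n<-C_0$.
\end{prop}

\begin{proof}
The series $\Theta$ is a unit of $\Z[[q]]$. By Proposition \ref{prop:Support}, it suffices to bound $n$ below for $E\in\cM$ of type $(r,c,n)$ with $A\cdot c\leq\alpha$.

Write $E/E_\tors=I_X(-jS)$. Comparing classes gives $r\leq j$ and $A\cdot c=A\cdot[X]$. Let $V$ be the schematic closure of $X\setminus S$. Then
\[
\omega\cdot[V]+S\cdot[V]=A\cdot[V]=A\cdot c\leq\alpha,
\]
and both terms on the left are nonnegative. So $\chi(\cO_V)$ is bounded below in terms of $\alpha$. No associated point of $V$ lies in $S$. Hence $P=V\cap S$ is finite of length $S\cdot[V]\leq\alpha$, and
\[
I_V(-iS)/I_V(-(i+1)S)\cong L_i:=I_{P/S}\otimes K_S^{-i}\qquad(i\in\Z).
\]

A power of the equation of $S$ kills both $E_\tors$ and $I_V/I_X$. So for $N\gg0$ the sheaf $G=I_V(-NS)$ is contained in $I_X(-jS)$, and this inclusion lifts to an embedding $G\subset E$. The quotient $Q=E/G$ is supported on $S$, and there is an exact sequence
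\[
0\to E_\tors\to Q\to I_V(-jS)/I_V(-NS).
\]
Since $Q$ is a quotient of $E\in\cM$, its two-dimensional Harder--Narasimhan factors have slope at least $0$. By Lemma \ref{lm:Semistable}(a), $H^2(Q)=0$ and $H^0(E_\tors)=0$. Also $H^0(L_i)=0$ for $i<0$. With $j_+=\max(j,0)$ we get
\[
\chi(Q)\leq h^0(Q)\leq\sum_{i=j_+}^{N-1}h^0(L_i).
\]
On the other hand,
\[
r+n=\chi(\cO_Y/G)-\chi(Q)=\chi(\cO_V)+\sum_{i=0}^{N-1}\chi(L_i)-\chi(Q).
\]
Using $r\leq j_+$, we obtain
\[
n\geq\chi(\cO_V)+\sum_{0\leq i<j_+}\bigl(h^0(L_i)-1\bigr)-\sum_{i\geq0}h^1(L_i).
\]
The subschemes $P\subset S$ of length at most $\alpha$ form a bounded family. So there is an $i_0$, depending only on $\alpha$, such that $h^1(L_i)=0$ and $h^0(L_i)\geq1$ for $i\geq i_0$. For $0\leq i<i_0$ the numbers $h^1(L_i)$ are bounded. This bounds $n$ below.
\end{proof}

\subsection{A fixed point equation}

\begin{lem}\label{lm:Fixed}
We have $\sM=TW_1\sM$.
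\end{lem}

\begin{proof}
Since $W=W_{(-\infty,-1)}W_1$, we have $W_1\sM=W_{(-\infty,-1)}^{-1}\sZ$. So we must show that
\[
(W^{-1}\sZ)(z)=\bigl(W_{(-\infty,-1)}^{-1}\sZ\bigr)(\tau z).
\]
Both sides are finite sums over sequences of semistable classes. The map $v\mapsto v(S)$ is a bijection from the classes of slope less than $0$ to those of slope less than $-1$. It preserves $J$ and the ordering by slope. Corresponding terms are equal, by \eqref{eqn:Equivariance} and $T\sZ=\sZ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}, except for its last paragraph]
Let $\cV\subset\cW$ consist of the arrays on whose support $n$ is bounded below on each level. By Proposition \ref{prop:Bound}, $\sM\in\cV$. Put $U=\Pi_+TW_1$.

Work on one level, and suppose that all entries of $\varphi\in\cV$ are $O(q^m)$. By Lemma \ref{lm:Semistable}(c) with $k=1$, the series $h_{\rho,\gamma}$ occurring in $W_1$ are power series. So all entries of $W_1\varphi$ are $O(q^m)$. The operator $\Pi_+T$ then multiplies by $q^{\deg c}$ with $\deg c\geq1$. Thus $U\varphi\in\cV$, and all its entries are $O(q^{m+1})$.

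Lemma \ref{lm:Fixed} gives $\sM=\Pi_-\sM+U\sM$. Iterating and letting the remainder tend to zero, we get
\[
\sM=\sum_{k\geq0}U^k\Pi_-\sM.
\]
Applying $W$ proves \eqref{eqn:Main}.

For a class $\beta'$, let $\mathsf e^{\beta'}\in\cW$ be the array obtained from \eqref{eqn:Array} on replacing $Z_\beta$ by $\delta_{\beta,\beta'}$. It is supported in degrees at least $\deg\beta'$, and so is $W^{-1}\mathsf e^{\beta'}$. Hence $\Pi_-W^{-1}\mathsf e^{\beta'}=0$ unless $s=S\cdot\beta'\geq0$. Since $\Pi_-\cW\subset\cV$, we may define
\begin{equation}\label{eqn:Psi}
\Psi_{\gamma,s}=\Bigl(W\sum_{k\geq0}U^k\,\Pi_-W^{-1}\mathsf e^{\beta'}\Bigr)_{0,\,\beta'+\gamma}.
\end{equation}
The coefficients in \eqref{eqn:Array}--\eqref{eqn:T} depend on the class only through its degree, so $\Psi_{\gamma,s}$ depends on $\beta'$ only through $s$. It vanishes unless $A\cdot\gamma=0$. Substituting $\sZ=\sum Z_{\beta'}\mathsf e^{\beta'}$ in \eqref{eqn:Main} gives \eqref{eqn:Linear}. That sum is finite because $\omega\cdot\beta'\leq A\cdot\beta$.

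If $S\cdot\beta<0$, then $\omega\cdot\beta'<\omega\cdot\beta$ in \eqref{eqn:Linear}. The assertion about GV invariants now follows from \eqref{eqn:GV} by induction on $\omega\cdot\beta$.
\end{proof}

\subsection{Rationality of the coefficients}
We prove the last paragraph of Theorem \ref{thm:Main}. Let $S$ be smooth, and let $\pi:Y_0\to S$ be a general Weierstrass model with coefficients in $H^0(-4K_S)$ and $H^0(-6K_S)$. It is a smooth Calabi--Yau 3-fold with integral fibres, whose class we call $f$. By \cite[\S6]{To1},
\begin{equation}\label{eqn:Fibre}
\sum_{s\geq0}Z_{sf}(-t)^s=\prod_{m\geq1}(1-t^m)^{-e(S)}\prod_{m,k\geq1}(1-q^kt^m)^{-k\,e(Y_0)}.
\end{equation}
Setting $q=0$ shows that $Z_{sf}\neq0$.

The map $\Pic S\to N_1(Y_0)$ is injective. For $\gamma\in\Pic S$ write $\Psi^S_{\gamma,s}$ for the series \eqref{eqn:Psi} of $Y_0$. By the description of $J$ in \S\ref{sec:VW}, the series $\Psi_{\gamma,s}$ of any other $Y$ is the sum of the $\Psi^S_{\gamma',s}$ over the $\gamma'\in\Pic S$ with image $\gamma$. This proves the assertion on dependence.

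Let $Z_{s,\gamma}$ be the finite sum of the series $Z_\beta$ of $Y_0$ with $\pi_*\beta=\gamma$ and $S\cdot\beta=s-\deg\gamma$. It vanishes unless $\gamma$ is effective or zero, and $Z_{s,0}=Z_{sf}$. Summing \eqref{eqn:Linear} over these $\beta$ gives
\[
\Psi^S_{\gamma,s}\,Z_{sf}=Z_{s,\gamma}-\sum_{0<\deg\gamma'\leq s}\Psi^S_{\gamma-\gamma',\,s-\deg\gamma'}\,Z_{s,\gamma'}.
\]
By induction on $s$, each $\Psi^S_{\gamma,s}$ is rational and invariant under $q\mapsto q^{-1}$. The same induction shows that, for fixed $s$, it is nonzero for only finitely many $\gamma$ of each degree. So $\Psi_{\gamma,s}$ is a finite sum of such functions. \qed

\subsection{Comparison with the predictions of mirror symmetry}
Let $S=\PP^2$, so that $\kappa=9$ and $H=3\ell$. We compute the first terms of $\Psi_{\ell,s}$ for $s=0,1,2$. Put $p=3-s$ and
\[
\eta_m=(m-D)\frac1{[\infty]!^3}=m+3(m-1)q+9(m-2)q^2+22(m-3)q^3+\cdots.
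\]
The array $\Pi_-W^{-1}\mathsf e^{\beta'}$ has two nonzero entries, $1$ at $(0,\beta')$ and $q^{-s}$ at $(1,\beta')$. Expanding \eqref{eqn:Psi} with the help of Lemma \ref{lm:Semistable}(b) gives
\[
\Psi_{\ell,s}=q^{1-s}\eta_p+q^p\eta_{p+1}\Psi_{\ell,s}+\binom{p+3}{2}q^{p+2-s}+O(q^{p+3-s}).
\]
The first two terms come from rank one sheaves with $c_1=-\ell$ and $c_1=-3\ell$. The third comes from two copies of $\cO(-2)$ and from $\cO(-2)^{\oplus2}$, for which $J=-\frac14$. Hence
\begin{align*}
\Psi_{\ell,0}&=3q+6q^2+9q^3+12q^4+O(q^5),\\
\Psi_{\ell,1}&=2+3q+6q^2+9q^3+O(q^4),\\
\Psi_{\ell,2}&=q^{-1}+2+4q+O(q^2).
\end{align*}

On the Weierstrass model over $\PP^2$, formula \eqref{eqn:Linear} reads $Z_{sf+\ell}=\Psi_{\ell,s}Z_{sf}$ for $s\leq2$. By \eqref{eqn:Fibre}, the nonzero invariants of the fibre classes are $n^0_{sf}=540$ and $n^1_{sf}=3$. We obtain
\[
(n^0,n^1)_{f+\ell}=(-1080,\,-6),\qquad (n^0,n^1,n^2)_{2f+\ell}=(143370,\,2142,\,9).
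\]
These are the values given by mirror symmetry \cite{CFKM,HKK}.

\section{Leading Gopakumar--Vafa Invariants}\label{sec:LeadingGV}

In this section we show that in high genus only sheaves of rank one contribute.

\subsection{Degree estimates}
For a real number $a<0$ put
\begin{equation}\label{eqn:Ma}
\sM^a=W_{(-\infty,a)}^{-1}\sZ=W_{[a,0)}\sM,\qquad Z^a=\sum_\beta\sM^a_{0,\beta}\,t^\beta.
\end{equation}
The array $\sZ$ is supported where $A\cdot c\geq0$ and $\omega\cdot c\geq0$. The same then holds for $\sM$ and $\sM^a$, and both agree with $\sZ$ where $\omega\cdot c=0$. So $Z^a-1$ has only terms of positive $\omega$-degree. By the proof of Lemma \ref{lm:Finite}, $Z^a$ has finitely many terms $q^nt^\beta$ with $n$ and $\omega\cdot\beta$ below given bounds. Thus $\log Z^a$ is defined.

\begin{lem}\label{lm:Estimate}
For every $\alpha$ there is a constant $C$ such that, for all $a<0$ and all $\beta$ with $A\cdot\beta\leq\alpha$, the coefficients of $t^\beta$ in $Z^a$ and in $\log Z^a$ are
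\[
O\bigl(q^{-(|a|/2+C)\,\omega\cdot\beta}\bigr).
\]
\end{lem}

\begin{proof}
Suppose $\sM^a(0,\beta,n)\neq0$. By \eqref{eqn:Ma}, $\sM$ is nonzero at $(0,\beta,n)+\sum v_i$ for some negative classes $v_i$ of slope at least $a$. The support condition gives $\sum|\deg v_i|\leq\omega\cdot\beta$. By Proposition \ref{prop:Bound} and Lemma \ref{lm:Semistable}(c) with $k=\lceil|a|\rceil$,
\[
n\geq-C_0-\frac{|a|}{2}\,\omega\cdot\beta.
\]
The positive values of $\omega\cdot\beta$ are bounded away from $0$, so $C_0$ can be absorbed into $C\,\omega\cdot\beta$. The resulting bound is additive in $\beta$, and all levels that occur are nonnegative. Hence the bound passes to the logarithm.
\end{proof}

Let $A\cdot\beta\leq\alpha$ and $b=\omega\cdot\beta>0$. A negative class of slope less than $-b/\kappa$ has degree less than $-b$. So $Z^{-b/\kappa}$ and $Z$ agree in $\omega$-degrees at most $b$, and therefore
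\begin{equation}\label{eqn:Castelnuovo}
Z_\beta,\ F_\beta=O\bigl(q^{-b^2/(2\kappa)-Cb}\bigr).
\end{equation}

\subsection{Contribution of the Hilbert schemes}

\begin{proof}[Proof of Theorem \ref{thm:Leading}]
Take $a=-b/(2\kappa)$. A sequence of negative classes of slope less than $a$ and total rank at least $2$ has total degree less than $-b$. So in $\omega$-degrees at most $b$, only single classes of rank one contribute to $W^{-1}_{(-\infty,a)}\sZ-\sZ$.

By \eqref{eqn:Array}, $\sZ_{1,\beta'}=q^{\deg\beta'}Z_{\beta'}$. Thus in these degrees $Z^a=Z-\Delta$, where
\[
\Delta=\sum_{\deg\gamma>b/2}\ \sum_{\beta'}\bigl((1+\deg\gamma+\deg\beta'-D)h_{1,-\gamma}\bigr)\,q^{\deg\beta'}Z_{\beta'}\,t^{\gamma+\beta'}.
\]
Every term of $\Delta$ has $\omega$-degree greater than $b/2$. Hence $\log Z^a=\log Z-\Delta/Z$ in $\omega$-degrees at most $b$. Lemma \ref{lm:Estimate} now gives
\begin{equation}\label{eqn:FLeading}
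F_\beta=\sum_{\deg\gamma>b/2}\Bigl(u_{\beta-\gamma}\,(1+\deg\gamma-D)h_{1,-\gamma}+u'_{\beta-\gamma}\,h_{1,-\gamma}\Bigr)+O(q^m),
\end{equation}
where $m=-b^2/(4\kappa)-Cb$.

By M\"obius inversion of \eqref{eqn:GV}, the difference $(-1)^{S\cdot\beta}B_\beta-F_\beta$ is a linear combination of the $F_{\beta/k}(q^k)$ with $k\geq2$. By \eqref{eqn:Castelnuovo} these are $O(q^{-b^2/(2k\kappa)-Cb})$, hence $O(q^m)$. So \eqref{eqn:FLeading} also holds for $(-1)^{S\cdot\beta}B_\beta$.

Finally we substitute \eqref{eqn:RankOne}. Since $D\log[\infty]!=-G_2$ and $g(\gamma)+\deg\gamma=\chi(\gamma)$,
\[
(1+\deg\gamma-D)\frac{q^{1-g(\gamma)}}{[\infty]!^{e(S)}}
=\frac{q^{1-g(\gamma)}}{[\infty]!^{e(S)}}\bigl(\chi(\gamma)-e(S)G_2\bigr).
\]
The theorem follows from \eqref{eqn:N}, because $1-g<m$.
\end{proof}

\subsection{Comparison with the formula of Guo and Zhou}
Let $S=\PP^2$, fix any class $\beta_0$, and put $\beta=\beta_0+d\ell$. Theorem \ref{thm:Leading} applies for $g>d^2/4+O(d)$, while $N^g_\beta=0$ for $g>d^2/2+O(d)$ by \eqref{eqn:Castelnuovo}. Writing $\gamma=(d-j)\ell$, we find that \eqref{eqn:Leading} is $q^{1-g(d)}$ times
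\[
\frac{[1]^2[2]}{[\infty]!^3}\sum_jq^{\,jd-j(j+3)/2}
\biggl(u_{\beta_0+j\ell}\Bigl(\binom{d+2-j}{2}-3G_2\Bigr)+u'_{\beta_0+j\ell}\biggr).
\]
Here $j<d/2+O(1)$, and the terms vanish for $j\ll0$. By \eqref{eqn:Castelnuovo}, the $j$-th term has order at least $j(d-j)-O(|j|+1)$. Apart from the factor $q^{jd}$, it depends on $d$ only through $\binom{d+2-j}{2}$. This is the pattern suggested at the end of \cite{GZ} for $\beta_0=0$, and we see that it holds for every $Y$ and every $\beta_0$.

For $\beta_0=0$ we have $u_0=1$ and $u'_0=0$. Moreover $u_\ell=-[3]Z_\ell$ and $u'_\ell=3q^3Z_\ell$, with $Z_\ell=3q/[1]^2$. The terms $j=0,1$ are then exactly the two terms of \eqref{eqn:GZ}.

For $\beta_0=f$ on the Weierstrass model we have $u_f=q^{-1}[1]Z_f$ and $u'_f=-q^{-1}Z_f$, with $Z_f=540q/[1]^2-3$. The term $j=0$ gives \eqref{eqn:Sample}.

\subsection{Further observations}
One may also take $a=-b/((r+1)\kappa)$ in Lemma \ref{lm:Estimate}. This expresses $Z_\beta$, up to $O(q^{-b^2/(2(r+1)\kappa)-Cb})$, through smaller classes and sheaves of total rank at most $r$. So the Vafa--Witten series enter one rank at a time as the genus decreases.

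Our results leave two matters untouched. The classes with $S\cdot\beta\geq0$ remain as input; their curves need not have any component in $S$. Also, we do not treat reducible exceptional divisors, or divisors contracted to a curve. For the latter, a Weyl symmetry of stable pair invariants is proved for Hirzebruch surfaces in \cite{BM}.

\end{document}
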